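# Randomness Saves a Linear Factor in the Size of Constant-Depth Circuits

Claude

*Autonomous unpublished manuscript*

## Abstract

A randomized circuit on $N$ variables can be made deterministic by taking $O(N)$ copies of it and fixing their random bits. This argument is due to Adleman (1978), and Ajtai and Ben-Or (1984) adapted it to constant-depth circuits. We prove that, in constant depth, the factor $N$ cannot be replaced by $N^{1-\delta}$ for any $\delta>0$.

More precisely, for every $a\ge1$ and $\varepsilon>0$ we construct an explicit *total* Boolean function that has bounded-error constant-depth circuits with $N^{a+\varepsilon}$ wires, while deterministic circuits of *every* fixed depth need $N^{a+1-\varepsilon}$ gates. The lower bound is unconditional, and it also holds for zero-error randomized circuits.

## 1 Introduction

A basic question of complexity theory is how much computation can be saved by tossing coins. For Boolean circuits, the saving is at most linear in the input length $N$. The majority of $O(N)$ independent runs errs with probability below $2^{-N}$, so one choice of the coins works for all inputs [Adl78, BG81]. This leaves the question whether the factor $N$ is necessary.

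The same factor appears for uniform algorithms. Following Doron, Moshkovitz, Oh, and Zuckerman [DMOZ20], Chen and Tell [CT21] showed under hardness assumptions that randomized time $T$ can be simulated in deterministic time $N\cdot T^{1+\varepsilon}$. Building on a protocol of Williams [Wil16], they also gave evidence that the factor $N$ is needed. That evidence is conditional on a nondeterministic counting variant of the Strong Exponential Time Hypothesis. The recently announced refutation of the hypothesis itself [OAI26] is a reason to look for unconditional results.

For general circuits, a polynomial gap for an explicit function would give a superlinear circuit lower bound, which is out of reach. In this paper we answer the question for constant-depth circuits.

### 1.1 The Cost of Derandomization in Constant Depth

Constant-depth circuits cannot compute majority. Ajtai and Ben-Or [AB84] showed that an *approximate* majority [Ajt83] is enough for Adleman's argument. Their simulation increases both the depth and the size. We recall the proof of the following form of it in Section 3.3.

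**Proposition 1.1** ([Adl78, AB84]). *If a function of $N$ variables has a bounded-error depth-$h$ circuit with $S\ge N$ wires, then it has a deterministic circuit of depth $h+O(1)$ with $O(NS)$ wires.*

**The cost in depth.** Viola [Vio14] proved, for a promise version of approximate counting, that a polynomial-size simulation must sometimes add two layers. Limaye, Srinivasan, and Tripathi [LST19] proved that some increase of depth is needed even if parity gates are allowed. These superpolynomial bounds disappear once the deterministic circuit has a few more layers.

**The cost in size.** To show that the size must grow, one needs a polynomial lower bound whose exponent does not depend on the depth. Rossman [Ros08] proved such a bound for $k$-Clique. His method has been extended to other patterns and to Orthogonal Vectors [Ama10, LRR17, CLSS26, Lin26, Chu26]. These proofs give input distributions on which small circuits fail, so they apply to randomized circuits too. As far as we know, no polynomial gap between randomized and deterministic size was known to survive an arbitrary constant increase of the depth, even for promise problems.

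**Query complexity.** Pointer functions separate deterministic from randomized query complexity for total functions [GPW15, ABB+17]. Recently, Ben-David and Kothari [BK26] and Ambainis, Iraids, and Kokainis [AIK26] showed that randomized query complexity can even be quadratically smaller than certificate complexity. Such results do not by themselves separate circuit sizes. A circuit can read its whole input, and it can use that input in place of random bits, as in [GW02].

### 1.2 Our Results

We show that Proposition 1.1 is essentially optimal at every polynomial size.

**Theorem 1.2.** *For all reals $a\ge1$ and $\varepsilon>0$, there is a polynomial-time computable family of total functions $F_N\colon\{0,1\}^N\to\{0,1\}$ with the following properties.*

1. *For all sufficiently large $N$, the function $F_N$ has a bounded-error randomized circuit of depth $O_{a,\varepsilon}(1)$ with at most $N^{a+\varepsilon}$ wires.*
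2. *For every fixed $h$ and all sufficiently large $N$, every deterministic or zero-error randomized depth-$h$ circuit for $F_N$ has at least $N^{a+1-\varepsilon}$ gates.*

The upper bound counts wires and the lower bound counts gates, so the separation holds for both measures. For $a=1$, it separates nearly linear randomized size from nearly quadratic deterministic size. Together with Proposition 1.1, it determines the exponent of the overhead.

**Corollary 1.3.** *Let $a\ge1$. Let $\gamma$ be the infimum of all $\gamma'$ such that every family of total functions with bounded-error constant-depth circuits of size $O(N^a)$ has deterministic constant-depth circuits of size $O(N^{a+\gamma'})$, where size is the number of wires. If $a>1$, then $\gamma=1$.*

*Proof.* Proposition 1.1 gives $\gamma\le1$. For small $\varepsilon>0$, Theorem 1.2 with $a-\varepsilon$ in place of $a$ gives $\gamma\ge1-2\varepsilon$. ∎

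**Organization.** Section 2 describes the proof, and Section 3 collects the tools. Section 4 constructs a query problem that can be solved in few rounds. Section 5 uses it to define our function and its randomized circuit. Section 6 proves the lower bound and Theorem 1.2. Section 7 lists open problems.

## 2 Overview of Our Techniques

Let $\mathbb F$ be a field with $q$ elements, and let $L<d$ be large constants. The input consists of $q^L$ small tables, so $N\approx q^L$. For each table $b$ and each $c\in\mathbb F^L$ there is a *test*. It asks whether the table contains the graph of a polynomial of degree less than $d$ whose $L$ highest coefficients are $c$. This is a variant of Andreev's polynomial function [And85]. One test costs about $q^{d-L}$ gates.

Arrange the tests in an array with rows $b$ and columns $c$. First consider the promise problem of distinguishing the all-zero array from an array with one almost full column. A randomized circuit evaluates a few random rows, at a cost of about $q^d$. Evaluating the whole array costs about $q^{L+d}$. We show that a deterministic circuit can do little better.

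### 2.1 Planting Many Witnesses and Deleting a Few

No fixed distribution can prove this, since the problem is easy for randomized circuits. The hard input has to depend on the circuit.

**Step 1: plant a witness in every table.** Start from a sparse random input on which all tests fail. Choose a random column, and in every table choose a random polynomial from that column. Regard the entries of these polynomials as free variables.

**Step 2: count monomials of medium degree.** Each gate becomes a multilinear polynomial in the free variables. We show that the expected number of its monomials with degree in $(s,2s]$ is about $q^{-d}$, where $s=d^2$. Tracing a computation to an intermediate scale goes back to [Ros08, LRR17]. We use the version of Chukhin [Chu26], which traces monomials and bounds them by Tal's Fourier tail estimate [Tal17].

**Step 3: delete.** Those arguments take a union bound to exclude *all* such monomials, which stops working at about $q^d$ gates. We allow the monomials to exist. If the circuit has far fewer than $q^{L+d}$ gates, then they touch only a small fraction of the tables, and we withdraw the planted polynomials from those tables.

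**Step 4: the circuit misses the rest.** Now every gate has degree at most $s$, because one multiplication cannot jump over the interval $(s,2s]$. With high probability, the output also has no nonconstant monomial of degree at most $s$. So the output is constant, although the remaining polynomials fill almost a whole column.

### 2.2 From a Promise Problem to a Total Function

To remove the promise, we need a total function of the array that is cheap for a randomized algorithm on *every* array. It must still distinguish the zero array from any single almost full column. This amounts to a separation of randomized query complexity from certificate complexity, and the existence of such a separation is due to [BK26, AIK26]. We also need the algorithm to run in a constant number of rounds under constant-depth control, so we give a complete construction.

As in [GPW15, ABB+17, BBG+21], candidates eliminate one another. Every two columns play a match, and the function asks for a dense column that wins all its matches. All matches of one dense column can be decided with few queries, and random pivots narrow the candidates down to one.

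### 2.3 Reaching Nearly Linear Size

In a circuit, each adaptive query needs a multiplexer to fetch its table. To keep this cost low, we use the query problem only on $q\times q$ arrays and compose it with itself $L$ times. A multiplexer then chooses among only $q=N^{O(1/L)}$ options.

## 3 Preliminaries

Logarithms are binary, and $[k]=\{1,\dots,k\}$.

### 3.1 Boolean Circuits

Our circuits have AND and OR gates of unbounded fan-in, and their inputs are literals and constants. We write $G(C)$ for the number of gates. In constructions we use negations freely, since moving them to the inputs at most doubles the size and preserves the depth.

A *randomized* circuit has additional inputs that receive independent uniform bits. It has *bounded error* if it is correct with probability at least $2/3$ on every input. A *zero-error* circuit has two outputs, *accept* and *reject*. An output equal to one always gives the correct answer, and on every input some output equals one with probability at least $1/2$.

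Let $\alpha$ be a gate whose inputs compute $\gamma_1,\dots,\gamma_t$. Its *prefixes* are the functions $\varphi_0,\dots,\varphi_t$, where $\varphi_i$ applies the operation of $\alpha$ to $\gamma_1,\dots,\gamma_i$. Thus $\varphi_0$ is constant and $\varphi_t$ is the function computed by $\alpha$. If $C$ has depth $h$, then every prefix has a depth-$h$ circuit with at most $G(C)$ gates.

### 3.2 Multilinear Polynomials and Fourier Tails

For a function $\varphi$ on $\{0,1\}^N$ and a variable $v$, let $\Delta_v\varphi=\varphi|_{x_v=1}-\varphi|_{x_v=0}$. For a set $J$ of variables, let $\Delta_J$ be the composition of the operators $\Delta_v$ for $v\in J$.

Suppose that an input $x$ is zero on a set $Y$. Leave the variables of $Y$ free, and fix the others as in $x$. By Möbius inversion, for every $J\subseteq Y$, the coefficient of $\prod_{v\in J}x_v$ in the multilinear polynomial of the restricted function equals $\Delta_J\varphi(x)$.

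Let $\mu_p$ be the distribution in which all variables independently equal one with probability $p$. Let $\widehat\varphi(S)$ be the coefficients of $\varphi$ in the orthonormal basis $\prod_{v\in S}(x_v-p)/\sqrt{p(1-p)}$. Differentiating this expansion and applying Parseval's identity gives

$$\mathbb E_{\mu_p}\big[(\Delta_J\varphi)^2\big]=\big(p(1-p)\big)^{-|J|}\sum_{S\supseteq J}\widehat\varphi(S)^2. \tag{1}$$

We use Tal's tail bound in its $p$-biased form.

**Theorem 3.1** ([Tal17]; [Chu26, Lemma 3.3]). *For every $h$ there is a constant $A_h$ with the following property. If $\varphi$ has a depth-$h$ circuit with at most $\sigma\ge2$ gates, then for all $0<p<1$ and $D\ge0$,*
$$\sum_{|S|\ge D}\widehat\varphi(S)^2\le4\cdot2^{-D/(A_h(\log\sigma)^{h-1})}.$$

### 3.3 Approximate Majority and Small-Bias Sets

**Theorem 3.2** ([Ajt83, Vio09]). *There is an integer $\kappa_0$ such that, for all large $w$, one can construct in time $\operatorname{poly}(w)$ a depth-three circuit with at most $w^{\kappa_0}$ wires and the following behavior. It outputs one on all $w$-bit strings with at least $2w/3$ ones, and zero on all strings with at most $w/3$ ones.*

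We write $\mathsf{AM}_w$ for the total function that this circuit computes.

**Theorem 3.3** ([AGHP92]). *For $0<\lambda<1$, one can construct in time $\operatorname{poly}(m/\lambda)$ a multiset $B\subseteq\mathbb F_2^m$ of size $O(m^2/\lambda^2)$ such that $|\mathbb E_{\beta\in B}\chi(\beta)|\le\lambda$ for every nontrivial character $\chi$.*

*Proof of Proposition 1.1.* Reduce the error to $2^{-6}$ by taking the majority of a constant number of copies. Put $w=\lceil6N^{1/\kappa_0}\rceil$, and feed $w^{\kappa_0}=O(N)$ independent copies into a tree of $\mathsf{AM}_w$ circuits of height $\kappa_0$.

If the children of a node err independently with probability at most $\eta\le2^{-6}$, then the node errs with probability at most $2^w\eta^{w/3}\le\eta^{w/6}$. So the root errs with probability at most $2^{-6N}$, and some choice of coins is correct on all inputs. The tree adds $O(N^2)=O(NS)$ wires. ∎

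## 4 A Tournament Between Columns

From now on, $q=2^m$ is sufficiently large and $\mathbb F$ is the field with $q$ elements. We identify its additive group with $\mathbb F_2^m$.

### 4.1 The Order of the Rows

For $j\in[m]$, let $B_j$ be the multiset of Theorem 3.3 with $\lambda=2^{-j}$. Let $\beta_1,\dots,\beta_R$ list the elements of $B_1$, then those of $B_2$, and so on, so that $R=O(m^2q^2)$. For $A\subseteq\mathbb F$ and $e\in\mathbb F$, let $t_A(e)$ be the least $i$ with $e+\beta_i\in A$.

**Lemma 4.1.** *If $|A|\ge q/8$, then $t_A(e)$ is defined for every $e$, and $\sum_e t_A(e)=O(qm^3)$.*

*Proof.* Let $D_0=\mathbb F$, and for $j\in[m]$ let $D_j=\{e:(e+B_j)\cap A=\varnothing\}$. Write $\delta=|D_j|/q$ and $\nu=|A|/q$. Expanding in characters and using the Cauchy–Schwarz inequality gives
$$0=\mathbb E_{e\in\mathbb F,\,\beta\in B_j}\big[1_{D_j}(e)\,1_A(e+\beta)\big]\ge\delta\nu-2^{-j}\sqrt{\delta\nu}.$$
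Hence $|D_j|\le8q\cdot4^{-j}$. In particular, $|D_m|\le8/q<1$, so $t_A(e)$ is always defined.

The search for $t_A(e)$ enters $B_j$ only if $e\in D_{j-1}$. Therefore $\sum_e t_A(e)\le\sum_{j=1}^m|D_{j-1}|\,|B_j|=O(qm^3)$. ∎

### 4.2 The Champion Function

Consider an array $z\in\{0,1\}^{\mathbb F\times\mathbb F}$, where $z(b,c)$ is the entry in row $b$ and column $c$. A column is *heavy* if $\mathsf{AM}_q$ outputs one on it. A heavy column has more than $q/3$ ones.

Two distinct columns $c$ and $c'$ play the following *match*. Scan the rows
$$c+c'+\beta_1,\quad c+c'+\beta_2,\quad\dots,\quad c+c'+\beta_R,$$
and stop at the first row in which at least one of the two columns has a one. If exactly one of them has a one there, it *beats* the other. If both do, or if there is no such row, the lexicographically smaller column beats the other.

A *champion* is a heavy column that beats all other columns. Put $\mathsf{Champ}(z)=1$ if $z$ has a champion, and $\mathsf{Champ}(z)=0$ otherwise.

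**Lemma 4.2.** *$\mathsf{Champ}$ is zero on the zero array. It is one on every array in which one column has at least $2q/3$ ones and all other columns are zero.*

*Proof.* The zero array has no heavy column. In the second case the nonzero column is heavy. By Lemma 4.1, each of its matches reaches one of its ones, so it beats every zero column. ∎

### 4.3 Finding the Champion in Few Rounds

An *oracle circuit* accesses $z$ only through *query gates*. Such a gate receives the $2m$ bits of an address $(b,c)$ and returns $z(b,c)$.

**Lemma 4.3.** *There is an absolute constant $\kappa_1\ge3$ such that the following holds for every fixed $L\ge1$ and all large $q$. The function $\mathsf{Champ}$ has a randomized oracle circuit of depth $O(L)$ with at most $q^{\kappa_1}$ wires, at most $q^{1+2/L}$ query gates, and error at most $q^{-3L-1}$ on every array.*

*Proof.* Let $\Gamma$ be a sufficiently large integer depending on $L$. We first describe an algorithm and then turn it into a circuit.

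To *examine* a column $c$, read it completely, and let $A$ be the set of its ones. In the next round, read the entries $z(c+c'+\beta_i,\,c')$ for all $c'\ne c$ and all $i\le t_A(c+c')$. These entries determine whether $c$ is heavy and the results of all its matches. If $|A|\ge q/8$, then by Lemma 4.1 there are $O(qm^3)$ of them.

The algorithm has three stages.

1. Draw $\Gamma m$ independent uniform rows and read them. Let $\mathcal C$ consist of the columns that have a one in at least a quarter of these draws.
2. Repeat the following $L$ times, as long as $\mathcal C$ is nonempty. Draw $\lceil\Gamma mq^{1/L}\rceil$ independent uniform *pivots* from $\mathcal C$ and examine them. Delete from $\mathcal C$ every column that a pivot beats.
3. If $\mathcal C$ is empty, reject. Otherwise examine its first column, and accept exactly when this column is a champion.

*Correctness.* By Hoeffding's inequality, except with probability $qe^{-\Gamma m/72}$, the first stage keeps all heavy columns and keeps only columns with at least $q/8$ ones. Assume that this happens. A champion is never deleted, so it suffices to show that at most one column survives the second stage.

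Consider an iteration that starts with $n\ge2$ columns, and put $y=nq^{-1/L}/4$. A column that is beaten by at least $y$ members of $\mathcal C$ survives with probability at most $e^{-\Gamma m/4}$. Suppose that no such column survives, and that $n'\ge1$ columns do survive. One of the survivors is beaten by at least $(n'-1)/2$ other survivors. Hence
$$n'-1<2y\le(n-1)\,q^{-1/L}.$$
Initially $n-1<q$, so at most one column remains after $L$ iterations.

*Implementation.* The algorithm has at most $2L+3$ rounds of queries. Each round requests a set $Q\subseteq\mathbb F\times\mathbb F$ of size at most $K$, where $K=O(q^{1+1/L}m^4)$. We represent $\mathcal C$, the set of pivots, $Q$, and the known entries of $z$ by bit vectors.

Apart from sampling and two counting tests, every step is given by a formula with a bounded number of quantifiers over $\mathbb F$ and $[R]$. Such a formula is a constant-depth circuit with $q^{O(1)}$ wires. The first counting test is heaviness, which Theorem 3.2 handles. The second is the threshold on $\Gamma m$ bits in stage 1. For it, split the bits into $\Gamma$ blocks of length $m$, and recognize each possible weight of each block by a DNF. Then take an OR over the suitable weight vectors, of which there are at most $(m+1)^\Gamma$. This uses at most $q^2$ wires for large $q$.

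To sample from a nonempty subset of $\mathbb F$ or $\mathbb F\times\mathbb F$, draw $\Gamma mq^2$ uniform points and output the first one that lies in the subset. This takes constant depth and $q^{O(1)}$ wires. It fails with probability at most $e^{-\Gamma m}$, and otherwise its output is uniform.

To read a requested set $Q$, send $\Gamma mK$ independent samples from $Q$ to query gates. A fixed element of $Q$ is missed with probability at most $e^{-\Gamma m}$. The answers are entered into the vector of known entries by comparing addresses.

In total, there are $O(q^{1+1/L}m^5)\le q^{1+2/L}$ query gates. All exponents hidden in $q^{O(1)}$ above are absolute, because $L$ and $\Gamma$ affect only constant and polylogarithmic factors. There are $q^{O(1)}$ failure events, each of probability at most $e^{-\Gamma m/72}$. A large enough $\Gamma$ gives the stated error. ∎

## 5 The Function and Its Randomized Circuit

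### 5.1 The Definition

Fix integers $L,\tau\ge1$, and put
$$d=L+\tau,\qquad s=d^2,\qquad k=d+2s(L+d+1).$$
From here on, constants in $O(\cdot)$ may depend on $L$ and $\tau$. Fix distinct points $\alpha_1,\dots,\alpha_k\in\mathbb F$.

A *table* is an element of $\{0,1\}^{[k]\times\mathbb F}$. For a polynomial $P\in\mathbb F[X]$ of degree less than $d$, its *graph* is $\{(i,P(\alpha_i)):i\in[k]\}$. Its *head* is the vector in $\mathbb F^L$ formed by its coefficients of $X^\tau,\dots,X^{d-1}$. A table *contains* $P$ if it equals one on the graph of $P$. For $c\in\mathbb F^L$, let $g_c(y)=1$ exactly when the table $y$ contains a polynomial with head $c$.

The input $x$ consists of one table $x_b$ for every $b\in\mathbb F^L$, so it has
$$N=kq^{L+1}$$
bits. For $0\le\ell\le L$ and strings $b,c\in\mathbb F^{L-\ell}$, define
$$\Phi_0(b,c)=g_c(x_b),\qquad\Phi_\ell(b,c)=\mathsf{Champ}\Big(\big(\Phi_{\ell-1}(bb',cc')\big)_{b',c'\in\mathbb F}\Big),$$
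where juxtaposition denotes concatenation. Let $F(x)$ be the value of $\Phi_L$ on the two empty strings. This is a total function, and it is computable in time $\operatorname{poly}(N)$ directly from the definition.

The lower bound uses only the following property of the composition.

**Lemma 5.1.** *If $g_c(x_b)=0$ for all $b$ and $c$, then $F(x)=0$. Moreover, $F(x)=1$ if there is $c^*\in\mathbb F^L$ such that*

- *$g_c(x_b)=0$ for all $b$ and all $c\ne c^*$, and*
- *$g_{c^*}(x_b)=0$ for fewer than $(q/3)^L$ indices $b$.*

*Proof.* The first claim follows from Lemma 4.2 by induction on $\ell$. In the setting of the second claim, the same induction gives $\Phi_\ell(b,c)=0$ whenever $c$ is not an initial segment of $c^*$.

Now let $c$ be the initial segment of $c^*$ of length $L-\ell$. We claim that if $\Phi_\ell(b,c)=0$, then at least $(q/3)^\ell$ extensions $\tilde b\in\mathbb F^L$ of $b$ satisfy $g_{c^*}(x_{\tilde b})=0$. This is clear for $\ell=0$.

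For $\ell\ge1$, all columns of the array defining $\Phi_\ell(b,c)$ are zero, except possibly the one given by the next symbol of $c^*$. By Lemma 4.2, that column has more than $q/3$ zeros. The induction hypothesis applies to each of these zeros, which proves the claim. The case $\ell=L$ gives the lemma. ∎

### 5.2 The Upper Bound

**Theorem 5.2.** *The function $F$ has a randomized circuit of depth $O(1)$ with $O(q^{d+\kappa_1+2})$ wires and error at most $1/q$.*

*Proof.* We construct circuits $C_0,\dots,C_L$. The circuit $C_\ell$ receives the string $c$ and the $q^\ell$ tables whose indices extend $b$, and it outputs $\Phi_\ell(b,c)$. The same circuit works for every $b$. Let $W_\ell$ be its number of wires and $\eta_\ell$ its worst-case error.

The circuit $C_0$ is deterministic. Given $c$ and a table $y$, it first computes
$$u_i=\sum_{j=1}^Lc_j\alpha_i^{\tau+j-1}\qquad(i\in[k]).$$
Each sum takes $L$ steps. A step is a function of $2m$ bits and is computed from its truth table with at most $q^3$ wires. Next, $C_0$ uses multiplexers to form the shifted table $y'(i,v)=y(i,v+u_i)$. Finally, it outputs
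$$\bigvee_{\deg P<\tau}\ \bigwedge_{i\in[k]}y'(i,P(\alpha_i))=g_c(y).$$
Thus $W_0=O(q^{\tau+3})$ and $\eta_0=0$.

To obtain $C_\ell$, take the oracle circuit of Lemma 4.3 and replace each query gate as follows. On the address $(b',c')$, a multiplexer with $O(q^{\ell+1})$ wires selects the tables whose indices extend $bb'$. It passes them, together with $cc'$, to a copy of $C_{\ell-1}$ that has its own coins. Since $L$ is fixed, the depth remains constant.

With $B=q^{1+2/L}$, we have
$$W_\ell\le q^{\kappa_1}+B\big(W_{\ell-1}+O(q^{\ell+1})\big).$$
Since $Bq^{\ell+1}\le B^\ell q^2$, induction gives $W_\ell=O(B^\ell q^{\tau+\kappa_1})$. As $B^L=q^{L+2}$, we obtain $W_L=O(q^{d+\kappa_1+2})$.

To bound the error, fix the coins of the oracle circuit, and consider the addresses that it queries when all answers are correct. Each copy of $C_{\ell-1}$ is wrong on its address with probability at most $\eta_{\ell-1}$. If none is wrong, then the actual run agrees with this ideal run. Since $B\le q^3$, we get $\eta_\ell\le q^{-3L-1}+q^3\eta_{\ell-1}$, and hence $\eta_L\le1/q$. ∎

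## 6 The Lower Bound at Every Fixed Depth

Throughout this section, put
$$p=q^{-1/(2s)}.$$
We prove a bound for all circuits that recognize a constant fraction of the zeros of $F$ and make no false claims. This covers both deterministic and zero-error circuits.

**Theorem 6.1.** *Fix $h$, and let $q$ be sufficiently large. Let $C$ be a depth-$h$ circuit such that $C(x)=1$ implies $F(x)=0$, and such that $\Pr_{x\sim\mu_p}[C(x)=1]\ge1/3$. Then*
$$G(C)>\frac{q^{L+d-1}}{(\log q)^{2sh+1}}.$$

### 6.1 A Gate Has Few Active Sets

A nonempty set $J$ of variables is *active* at a gate on an input $x$ if $x$ is zero on $J$ and $\Delta_J\varphi(x)\ne0$ for some prefix $\varphi$ of the gate.

The next lemma adapts the proof of [Chu26, Lemma 4.3], from which we take the device of passing to differences of consecutive prefixes. This device makes the bound independent of the fan-in.

**Lemma 6.2.** *Fix $h$, $j\ge1$, and $\kappa\ge1$. Let $C$ be a depth-$h$ circuit on $N$ variables with at most $N^\kappa$ gates. For every gate of $C$ and $x\sim\mu_p$, the expected number of active sets of size $j$ is $O\big(p^{-j}(\log N)^{hj}\big)$.*

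*Proof.* Let $\varphi_0,\dots,\varphi_t$ be the prefixes of the gate. A repeated input does not create a new prefix, so we may assume that $t\le N^\kappa+2N+2$. Put $\psi_i=\varphi_i-\varphi_{i-1}$.

On each input, the sequence of prefixes changes its value at most once. So $\sum_i\psi_i^2\le1$ pointwise. By Parseval's identity, the weights
$$w(S)=\sum_{i=1}^t\widehat{\psi_i}(S)^2$$
have total at most one.

By Theorem 3.1, there is $D=O((\log N)^h)$ such that every prefix has Fourier weight at most $1/(4tN^j)$ on sets of size at least $D$. Since $\widehat{\psi_i}(S)^2\le2\widehat{\varphi_i}(S)^2+2\widehat{\varphi_{i-1}}(S)^2$, we obtain $\sum_{|S|\ge D}w(S)\le N^{-j}$.

Fix a set $J$ of size $j$. If $J$ is active, then $x$ is zero on $J$. Moreover, since $\varphi_0$ is constant, one of the integers $\Delta_J\psi_i(x)$ is nonzero. These integers do not depend on the variables in $J$. By (1),
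$$\Pr[J\text{ is active}]\le(1-p)^j\sum_i\mathbb E\big[(\Delta_J\psi_i)^2\big]=p^{-j}\sum_{S\supseteq J}w(S).$$
Summing over $J$ bounds the expected number of active sets by
$$p^{-j}\sum_S\binom{|S|}{j}w(S)\le p^{-j}(D^j+1).\qquad∎$$

### 6.2 Planting a Polynomial in Every Table

Draw $x\sim\mu_p$. Independently of $x$, draw a uniform $c^*\in\mathbb F^L$. Given $c^*$, draw independent uniform polynomials $P_b$ with head $c^*$, one for each $b\in\mathbb F^L$. The set of *planted variables* is
$$\Pi=\{(b,i,P_b(\alpha_i)):b\in\mathbb F^L,\ i\in[k]\}.$$

**Lemma 6.3.** *Every fixed nonempty set $J$ of variables satisfies $\Pr[J\subseteq\Pi]\le1/q$. If $|J|>s$, then $\Pr[J\subseteq\Pi]\le q^{-d}$.*

*Proof.* Given $c^*$, the constant term of each $P_b$ is uniform and independent of its other coefficients, because $\tau\ge1$. So each variable is planted with conditional probability $1/q$, and these events are conditionally independent across tables. This gives the first claim.

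Let $|J|>s=d^2$. If two variables of $J$ have the same $b$ and $i$, the probability is zero, so assume that they do not.

Suppose that some table $b$ contains $d$ variables of $J$. Without conditioning on $c^*$, the polynomial $P_b$ is uniform among all polynomials of degree less than $d$. It takes $d$ prescribed values at distinct points with probability $q^{-d}$.

Otherwise, $J$ meets at least $d$ tables. Choosing one variable in each of $d$ tables and conditioning on $c^*$ again gives the bound $q^{-d}$. ∎

Call the outcome *clean* if, for every $b$, setting the graph of $P_b$ to one in $x_b$ produces a table that contains no polynomial of degree less than $d$ other than $P_b$.

**Lemma 6.4.** *The outcome is clean with probability at least $1-1/q$. Also, $\Pr[F(x)=1]\le1/q$.*

*Proof.* A polynomial $P\ne P_b$ of degree less than $d$ agrees with $P_b$ at fewer than $d$ points. So the modified table contains $P$ with probability at most $p^{k-d}=q^{-(L+d+1)}$. There are at most $q^{L+d}$ pairs $(b,P)$, which gives the first claim.

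Similarly, the probability that some table of $x$ itself contains a polynomial of degree less than $d$ is at most $q^{L+d}p^k\le1/q$. Lemma 5.1 now gives the second claim. ∎

### 6.3 The Deletion Argument

*Proof of Theorem 6.1.* Suppose that $G(C)\le q^{L+d-1}/(\log q)^{2sh+1}$. We may assume that the output of $C$ is a gate, by adding a gate of fan-in one if $C$ has none. The size of $C$ is polynomial in $N$, so Lemma 6.2 applies, and $\log N=O(\log q)$.

Call a pair consisting of a gate and a set $J\subseteq\Pi$ an *obstacle* if $s<|J|\le2s$ and $J$ is active at that gate on $x$. Activity depends only on $x$, and $\Pi$ is independent of $x$. By Lemmas 6.2 and 6.3 and the equality $p^{-2s}=q$, the expected number of obstacles is at most
$$G(C)\sum_{j=s+1}^{2s}q^{-d}\cdot O\big(p^{-j}(\log q)^{hj}\big)=O\big(G(C)\,q^{1-d}(\log q)^{2sh}\big)=o(q^L).$$

In the same way, the expected number of sets $J\subseteq\Pi$ with $1\le|J|\le s$ that are active at the output gate is at most
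$$\sum_{j=1}^sq^{-1}\cdot O\big(p^{-j}(\log q)^{hj}\big)=O\big(q^{-1/2}(\log q)^{sh}\big)=o(1).$$

By Markov's inequality, Lemma 6.4, and the hypothesis on $C$, the following four conditions hold together with probability at least $1/3-o(1)$:

- (a) $C(x)=1$;
- (b) the outcome is clean;
- (c) there are fewer than $(q/3)^L$ obstacles;
- (d) no set $J\subseteq\Pi$ with $1\le|J|\le s$ is active at the output gate.

Fix such an outcome. For each obstacle, *discard* one table that contains a variable of its set $J$. By (c), fewer than $(q/3)^L$ tables are discarded.

Let $Y$ consist of the planted variables that are zero in $x$ and lie in tables that were not discarded. Leave the variables of $Y$ free, and fix all others as in $x$. By Section 3.2, if a restricted prefix of a gate has a nonconstant monomial with variable set $J$, then $J$ is active at that gate. No obstacle has its set inside $Y$. Hence no restricted prefix has a monomial whose degree lies in $(s,2s]$.

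We claim that all restricted prefixes have degree at most $s$. We go through the gates in topological order, and through the prefixes of each gate in order. Literals and constants have degree at most one, and $\varphi_0$ is constant. The prefix $\varphi_i$ equals either
$$\varphi_{i-1}\gamma_i\qquad\text{or}\qquad\varphi_{i-1}+\gamma_i-\varphi_{i-1}\gamma_i,$$
where $\gamma_i$ is the $i$th input of the gate. By induction, both $\varphi_{i-1}$ and $\gamma_i$ have degree at most $s$. So $\varphi_i$ has degree at most $2s$, and by the previous paragraph it has degree at most $s$.

In particular, the restricted output has degree at most $s$. By (d), it is constant. Let $x'$ be obtained from $x$ by setting all variables of $Y$ to one. Then (a) gives $C(x')=C(x)=1$.

On the other hand, by (b), the table $x'_b$ contains no polynomial of degree less than $d$ other than $P_b$. So $g_c(x'_b)=0$ for all $b$ and all $c\ne c^*$. Every table that was not discarded contains $P_b$ and therefore satisfies $g_{c^*}(x'_b)=1$. Lemma 5.1 gives $F(x')=1$, which contradicts the hypothesis on $C$. ∎

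### 6.4 Choosing the Parameters

*Proof of Theorem 1.2.* Choose $L$ so large that
$$\frac{\kappa_1+3}{L}<\varepsilon\qquad\text{and}\qquad\frac{a+2}{L+1}<\varepsilon.$$
Put $\tau=\lfloor(a-1)L\rfloor+1$, so that $aL<d\le aL+1$. For a large input length $N$, let $q$ be the largest power of two with $kq^{L+1}\le N$. Let $F_N$ apply $F$ to the first $kq^{L+1}$ variables and ignore the others. Then $N=\Theta(q^{L+1})$ and $N\ge q^L$.

By Theorem 5.2, the function $F_N$ has a bounded-error constant-depth circuit with $O(q^{aL+\kappa_1+3})$ wires. This is at most $N^{a+\varepsilon}$ for large $N$.

For the lower bound, first fix the ignored variables. Given a deterministic circuit for $F$, its negation satisfies the hypotheses of Theorem 6.1, by Lemma 6.4. Given a zero-error circuit, its *reject* output equals one with probability at least $(1-1/q)/2\ge1/3$ over $x\sim\mu_p$ and the coins. Fix coins that attain this average. The resulting circuit again satisfies the hypotheses of Theorem 6.1.

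In both cases, the number of gates exceeds
$$\frac{q^{(a+1)L-1}}{(\log q)^{2sh+1}}=N^{a+1-\frac{a+2}{L+1}-o(1)},$$
which is at least $N^{a+1-\varepsilon}$ for large $N$. ∎

## 7 Open Problems

Our randomized circuit errs on both sides, because a false zero in an inner array can create a false champion in the outer array. Adleman's original argument concerned one-sided error.

**Question 7.1.** Does Theorem 1.2 hold with one-sided error for every $a\ge1$?

The depth of our randomized circuit grows as $\varepsilon$ decreases.

**Question 7.2.** Is there a single family of total functions for which the gap between randomized and deterministic constant-depth size is $N^{1-o(1)}$? How large can the gap be if the randomized circuit has depth three?

Our lower bound depends on Fourier concentration, which fails in the presence of parity gates. It says nothing about general circuits.

**Question 7.3.** Is a polynomial overhead in size necessary for derandomizing constant-depth circuits with parity gates, if the depth may increase by any constant?

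## 8 Use of AI

This paper, including its proofs, was written by an AI model.
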